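\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Hh}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ff}{\mathbb F}
\newcommand{\ZZ}{\mathbf Z}
\newcommand{\z}{\mathbf z}
\newcommand{\n}{\mathbf n}
\newcommand{\RF}{\mathsf F}
\newcommand{\RD}{\mathsf D}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Lower-order terms in the hyperelliptic ensemble]
{The Exponent $5/23$ in the Mean Value of $L(\tfrac12,\chi_D)$\\ in the Hyperelliptic Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For odd $q$, the first moment of quadratic Dirichlet $L$-functions over
$\mathcal H_{2g+1}$ is known, by work of Florea and Jung, up to an error
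$O(q^{g(1+\varepsilon)/2})$. We give an expansion in terms $P(g)q^{\theta g}$, with $P$ a
quasi-polynomial and $\theta$ rational, whose error is $O(4^gq^{(5/23+\varepsilon)g})$.
We also show that $5/23$ is optimal as $q\to\infty$: the exponents that really occur form
an infinite sequence converging to it. The proof combines eight functional equations with
a vanishing theorem for the cohomology modulo $2$ of spaces of coprime polynomials.
\end{abstract}
\maketitle

\section{Introduction}

For an odd prime power $q$, let $\Hh_n$ denote the set of monic square-free polynomials of
degree $n$ in $\Ff_q[T]$. This paper concerns the expansion, as $g\to\infty$, of
$$
M_1(g)=\sum_{D\in\Hh_{2g+1}}L(\tfrac12,\chi_D).
$$
The leading term is due to Andrade and Keating \cite{AK}. Florea \cite{Fl} discovered a
term of size $gq^{2g/3}$. Jung \cite{Ju} completed that term and treated all odd $q$,
obtaining
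\begin{equation}\label{eq:jung}
M_1(g)=(c_1g+c_0)q^{2g}+(\alpha_{g\bmod3}\,g+\beta_{g\bmod3})q^{2g/3}
+O_{q,\e}(q^{g(1+\e)/2})
\end{equation}
with explicit coefficients. The same error exponent is reached for even degree in
\cite{Ju2}, and we know of no smaller one in the literature.

We show that, for large $q$, the expansion continues far beyond $q^{g/2}$, and we find
where it stops. A \emph{quasi-polynomial} is a polynomial in $g$ whose coefficients are
periodic in $g$.

\begin{theorem}\label{thm:main}
There is a sequence of rational numbers $\theta_0>\theta_1>\cdots$, independent of $q$ and
with limit $5/23$, having the following property. For every odd prime power $q$ there are
quasi-polynomials $P_{i,q}$ such that, for all $\e>0$ and $g\ge1$,
\begin{equation}\label{eq:main}
M_1(g)=\sum_{\theta_i>5/23+\e}P_{i,q}(g)\,q^{\theta_ig}
+O_{q,\e}\bigl(4^gq^{(5/23+\e)g}\bigr).
\end{equation}
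The degree and the period of $P_{i,q}$ are bounded in terms of $i$ alone.
\end{theorem}

\begin{theorem}\label{thm:sharp}
Let $j$ be a sufficiently large integer with $j\equiv5\bmod8$ and $j\not\equiv9\bmod23$.
Then $\frac5{23}+\frac1{23j}$ is one of the $\theta_i$. For all sufficiently large $q$,
the corresponding $P_{i,q}$ is nonzero, of degree at least $4$.
\end{theorem}

Thus for $q\ge q_0(\e)$ the moment has a finite expansion with error
$O(q^{(5/23+\e)g})$, which is $O(|D|^{5/46+\e})$ in terms of the conductor. The exponent
cannot be lowered: given $C$ and $K$, for all large $q$ the moment is not a sum of $K$
terms $P(g)q^{\theta g}$ and an error $O(C^gq^{5g/23})$.

The error in \eqref{eq:main} is smaller than that in \eqref{eq:jung} for every $q\ge137$.
For smaller $q$ we obtain no improvement, and we do not know whether the factor $4^g$ can
be removed. The terms of \eqref{eq:main} are residues of
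$$
\M(X)=\sum_{g\ge0}M_1(g)X^g,
$$
which we continue meromorphically to $|X|<\frac14q^{-5/23}$. We do not give closed
formulas for all of them.

The proof embeds $\M$ in a class of double Dirichlet series stable under the functional
equations in both variables. The matrices expressing these equations are a form of the
Chinta--Gunnells action \cite{CG}. Diaconu \cite{Di} used multiple Dirichlet series to find
a secondary term in the cubic moment. Diaconu and Twiss \cite{DT} conjectured infinitely
many secondary terms in the moments of order at least four, and Diaconu, Pa\c sol and Popa
\cite{DPP} found them in a weighted fourth moment, using the root system $D_4^{(1)}$. After
eight functional equations, the same root system appears inside the first moment. Our
residue formula in Lemma~\ref{lem:poles} follows the pattern of \cite{DT}. The
cohomological input rests on the relation between configuration spaces and shuffle algebras
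of Ellenberg--Tran--Westerland \cite{ETW} and Kapranov--Schechtman \cite{KS}. For other
homological approaches to moments and character sums, see \cite{BDPW,Ma}.

Sections~\ref{sec:prelim} and \ref{sec:eight} reduce Theorem~\ref{thm:main} to two
statements that are proved cohomologically in Section~\ref{sec:cont}.
Section~\ref{sec:sharp} proves Theorem~\ref{thm:sharp}.

\section{Preliminaries and the reflections of the double series}\label{sec:prelim}

In this section we attach a double Dirichlet series to a triple of local factors, and we
compute the effect of a functional equation on the triple.

\subsection{Notation and Laurent series in the large $q$ limit}

Put $\kappa=q^{-1/2}$, $e=q^{-1}$, $|f|=q^{\deg f}$ and $\Hh=\bigcup_{n\ge0}\Hh_n$. The
letter $P$ under a product denotes a monic prime. Let $\chi_D(f)=\bigl(\frac Df\bigr)$ and
$\mathcal L(Y,\chi)=\sum_{f\text{ monic}}\chi(f)Y^{\deg f}$. For $D\in\Hh_n$, the
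functional equation \cite{Ro} reads
\begin{equation}\label{eq:fe}
\mathcal L(\kappa r,\chi_D)=\mathcal L(\kappa/r,\chi_D)\cdot
\begin{cases}r^{n-1},&n\text{ odd},\\
r^{n-2}\dfrac{1-\kappa r}{1-\kappa/r},&n\text{ even}.\end{cases}
\end{equation}
This includes $D=1$. It also holds for $\bigl(\frac\cdot D\bigr)$, which by reciprocity is
the character of $\sqrt{(-1)^nD}$.

It is convenient to treat $q$ as a variable. For a complex function $a$ of the odd prime
power $q$, of polynomial growth, put $v(a)=\sup\{N:a(q)=O(q^{-N})\}$. Let $\Lambda$ be the
separated completion of the ring of these functions with respect to $v$.

Given variables $\mathbf x=(x_1,\dots,x_n)$, a \emph{monomial} is an expression
$\kappa^k\mathbf x^\alpha$ with integer exponents. A \emph{binomial} is $1-\nu$, with
$\nu\ne1$ a monomial. A \emph{weight} is a choice of real numbers $v(x_i)$, and it gives the
term $a\mathbf x^\alpha$ the weight $v(a)+\sum\alpha_iv(x_i)$. A Laurent series over
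$\Lambda$ \emph{converges at $v$} if the weights of its terms tend to infinity. So
convergence depends only on the exponents of $q$ in the coefficients, and not on implied
constants.

A function on an open set of weights is \emph{holomorphic} if it is locally a convergent
Laurent series. It is \emph{meromorphic} if it is locally the quotient of such a series by
a product of binomials. The binomial $1-\nu$ is invertible near $v$ if $v(\nu)\neq0$. It is
never a zero divisor: if $v(\nu)=0$ and $F=\nu F\ne0$, then $F$ has infinitely many terms
of the same weight. On a connected set, a holomorphic function is a single Laurent series,
and meromorphic functions that agree near one weight agree everywhere.

A formal integer combination of monomials is \emph{small at $v$} if it equals
$\varphi(\nu_1,\dots,\nu_k)$, where $\varphi\in\Z[[z_1,\dots,z_k]]$ has no constant term
and the \emph{generators} $\nu_i$ are monomials of positive weight. For a series $b$, let
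$b_P$ be obtained by raising every monomial to the power $\deg P$. If $A-1$ is small, then
$A=\prod_\nu(1-\nu)^{m_\nu(A)}$ for unique integers $m_\nu(A)$, with $v(\nu)>0$. Put
$$
E(A)=\prod_{\nu\ne e}(1-q\nu)^{m_\nu(A)} .
$$
Since $\prod_P(1-\nu^{\deg P})=1-q\nu$, this is the Euler product $\prod_PA_P$ with any
power of $1-qe=0$ omitted. It is multiplicative in $A$. It is meromorphic, and near $v$ it
is invertible apart from the finitely many factors with $v(\nu)=1$.

\subsection{The double Dirichlet series}

For $b,c\in\Z[[\z]]$ without constant term and $i,l\in\{0,1\}$, define
$$
Z_{il}(b,c)=\sum_{\substack{D,f\in\Hh\\ \deg D\equiv i,\ \deg f\equiv l\ (2)}}
\frac{\chi_D(f)}{|Df|^{1/2}}\prod_{P\mid D}b_P\prod_{P\mid f}c_P\ \in\Lambda[[\z]].
$$
Scaling $T$ by a nonsquare multiplies $\chi_D(f)$ by $(-1)^{\deg D\deg f}$, so $Z_{11}=0$.
The following square-root cancellation statement is proved in Section~\ref{sec:cont}.

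\begin{proposition}\label{prop:cont}
For each $\tau>0$ there is a finite product $Q$ of binomials $1-q\z^{2\alpha}$, with
$\alpha\ge0$, such that the series $QZ_{il}(b,c)$ converge whenever all the variables have
weight at least $\tau$.
\end{proposition}

A triple $h=(A,B,C)$ is \emph{dominant at $v$} if $A-1$, $B$ and $C$ are small at $v$, with
generators containing only even powers of $\kappa$. For such a triple put
$$
\ZZ(h)=E(A)\cdot\bigl(Z_{00},\ \kappa^{-1}Z_{10},\ \kappa^{-1}Z_{01}\bigr)(B/A,C/A).
$$
Here $Z_{il}$ is defined by substituting the generators in $(QZ_{il})/Q$. The parity
condition gives $q\nu^2\ne1$ for every product $\nu$ of generators, so $\ZZ(h)$ is
meromorphic near $v$.

This does not depend on the choice of generators. To see this, first make the substitution
with the $e$ in the generators treated as an indeterminate. Then $Z_{il}$ becomes a formal
series depending only on $B/A$ and $C/A$. Two choices therefore give fractions $F_1/Q_1$,
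$F_2/Q_2$ with $F_1Q_2=F_2Q_1$, and we may put $e=1/q$ in this convergent identity.

\subsection{Reflections}

For a monomial $r$, define the linear map $\RF_r(A,B,C)=(A',rB,C')$ by
$$
A'\pm\kappa C'=\frac{1\mp\kappa r}{1\mp\kappa/r}\,(A\pm\kappa C).
$$
Equivalently,
\begin{equation}\label{eq:F}
(1-e/r^2)\,\RF_r\begin{pmatrix}A\\B\\C\end{pmatrix}
=\begin{pmatrix}(1-e)A+e(r^{-1}-r)C\\ (r-e/r)B\\ (1-e)C+(r^{-1}-r)A\end{pmatrix}.
\end{equation}
Define $\RD_r$ in the same way, with the second and third entries interchanged.

\begin{lemma}\label{lem:wall}
Let $r\ne1$ be a monomial, even in $\kappa$, with $v(r)=0$. Let $h=(A,B,C)$, and suppose
that $(A,B,C-r)$ is dominant at $v$.
\begin{enumerate}
\item Near $v$, the triple $h$ is dominant where $r$ has positive weight, and $\RF_rh$ is
dominant where $r$ has negative weight.
\item Both $\ZZ(h)$ and $\ZZ(\RF_rh)$ continue meromorphically to a neighbourhood of $v$,
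and
$$
\ZZ(h)=r^{-2}\,\RF_r\,\ZZ(\RF_rh).
$$
\item Near $v$, the function $\ZZ(h)/E(A-erC)$ has a denominator made of binomials
$1-q\nu^2$, where $\nu$ is a product of nonnegative powers of $e$, $r$ and the generators.
\end{enumerate}
The same holds for $\RD_r$, with $B$ and $C$ interchanged.
\end{lemma}

\begin{proof}
Put $A^\flat=A-erC$, $\beta=B/A^\flat$ and $\gamma=(C-rA)/A^\flat$. Then $A^\flat-1$,
$\beta$ and $\gamma$ are small at $v$, and
\begin{equation}\label{eq:flat}
\begin{gathered}
h=A^\flat\,h(r,\beta,\gamma),\qquad \RF_rh=A^\flat\,h(1/r,r\beta,\gamma),\\
\text{where}\quad
h(r,\beta,\gamma)=\Bigl(\frac{1+er\gamma}{1-er^2},\ \beta,\ \frac{r+\gamma}{1-er^2}\Bigr).
\end{gathered}
\end{equation}
This proves (1).

Now regard $r$ and the generators $\z$ of $\beta,\gamma$ as independent variables, and
write $\ZZ(h(r,\beta,\gamma))=(W_{00},\kappa^{-1}W_{10},\kappa^{-1}W_{01})$ and
$W_{11}=0$. Summing over $f$ gives
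\begin{equation}\label{eq:W}
W_{i0}\pm W_{i1}=\sum_{\deg D\equiv i}\frac{\prod_{P\mid D}\beta_P}{|D|^{1/2}}\,
\mathcal L(\pm\kappa r,\chi_D)\prod_P\bigl(1+(\pm\kappa)^{\deg P}\chi_D(P)\gamma_P\bigr).
\end{equation}
Apply Proposition~\ref{prop:cont} with the generators $r$, $er$ and $\z$. It gives $Q$,
which we may take divisible by $1-qr^2$, such that $QW_{il}$ converges when $r$ and all
the $z$'s have weight $\tau$. By \eqref{eq:W}, the coefficient of $\z^\alpha$ in $QW_{il}$
is a polynomial in $r$ of degree at most $|\alpha|+O(1)$. So $QW_{il}$ also converges when
$v(r)\ge-\tau$ and the $z$'s have weight at least $3\tau$. Taking $\tau$ small gives the
continuation of $\ZZ(h)$, as well as (3). The same argument applies to $\RF_rh$.

Replacing $\beta$ by $r\beta$ multiplies the term $D$ of \eqref{eq:W} by $r^{\deg D}$.
Hence \eqref{eq:fe} gives the identity in (2), coefficient by coefficient in $\z$. For
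$\RD_r$, sum over $D$ first.
\end{proof}

\section{Eight reflections and proof of the main theorem}\label{sec:eight}

We now apply Lemma~\ref{lem:wall} eight times to the triple attached to the first moment,
and then pass from $\Lambda$ to a fixed value of $q$.

\subsection{The local computation}

Take two variables $x,y$, and put $u=\kappa x$, $w=v(u)$ and $\sigma=v(y)$. Let
$$
h_0=(1-ey^2)^{-1}\bigl(1,\ x(1-ey^2),\ y\bigr).
$$
By \eqref{eq:W}, the second entry of $\ZZ(h_0)$ is
\begin{equation}\label{eq:gen}
\mathcal Z(u,y)=\kappa^{-1}\sum_{D\in\Hh,\ \deg D\text{ odd}}
\mathcal L(\kappa y,\chi_D)u^{\deg D},
\qquad \mathcal Z(u,1)=\kappa^{-1}u\,\M(u^2).
\end{equation}
Define the following monomials:
\begin{align*}
r_1&=x,& r_2&=yr_1,& v(r_1)&=w-\tfrac12,\\
r_3&=u^2r_2,& r_4&=yr_3,& v(r_3)&=3w-\tfrac12+\sigma,\\
r_5&=u^2yr_3^2,& r_6&=y^2r_5,& v(r_5)&=8w-1+3\sigma,\\
r_7&=r_5r_6/r_4,& r_8&=yr_7,& v(r_7)&=13w-\tfrac32+6\sigma,\\
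\eta&=u^2r_5r_7,&&& v(\eta)&=23w-\tfrac52+9\sigma.
\end{align*}
Let $R_k=\RD_{r_k}$ for $k=1,4,7$ and $R_k=\RF_{r_k}$ for $k=2,3,5,6,8$. Put
$h_k=(A_k,B_k,C_k)=R_kh_{k-1}$.

\begin{lemma}\label{lem:table}
Let $\sigma=0$. For $w$ in the range shown, $A_k-1$ is small, and $B_k$, $C_k$ differ from
the entries shown by small series.
$$
\begin{array}{c|c|c|c}
k&w&B_k&C_k\\\hline
0&[1/2,\,2]&r_1&y\\
1&1/2&1/r_1&r_2\\
2&[1/6,\,1/2]&y&1/r_2+r_3\\
3&1/6&r_4&1/r_3\\
4&[1/8,\,1/6]&1/r_4&y+r_5+r_6\\
5&1/8&0&y+1/r_5+r_6\\
6&[3/26,\,1/8]&r_7&y+1/r_5+1/r_6\\
7&3/26&1/r_7&r_8\\
8&[5/46,\,3/26]&y&1/r_8+\eta(1+y^2)^2
\end{array}
$$
\end{lemma}

\begin{proof}
The entries shown have nonnegative weight. We may therefore multiply a triple by any series
of the form $1+\text{small}$, and we write $\sim$ for this operation. In row $k$ we have
$v(r_i)\le0$ for $i\le k$, so we may drop the factors $1-e/r_i^2$ in \eqref{eq:F}.

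Put $L=1-u^2-u^2y^2$. Using $ex^2=u^2$, direct multiplication gives
\begin{gather*}
h_1\sim\bigl(1-u^2+eu^2y^2-e^2y^2,\ \ (L+eu^2y^2)/x,\ \ xy-ey/x\bigr),\\
h_2\sim\begin{pmatrix}L+eu^2(1+y^2)-e^2u^2y^2+e^3y^2-e^3/u^2\\
\bigl(y-e^2/(u^2y)\bigr)(L+eu^2y^2)\\
(1-ey^2)(r_3+L/r_2)\end{pmatrix}.
\end{gather*}
This proves rows $0$ to $2$.

Now let $5/46\le w\le1/6$. Write $O(\nu)$ for a series whose monomials have weight at
least $v(\nu)$. We have $e=O(u^6)$, $er_3^2=u^6y^2$ and $1/r_2=u^2/r_3$. So, successively,
\begin{align*}
h_2&\sim\bigl(L+O(u^6),\ yL+O(u^6),\ r_3+u^2L/r_3+O(u^6r_3)\bigr),\\
h_3&\sim\bigl(L+O(u^6),\ r_4L+O(u^6r_3),\ (1+u^2)L/r_3+r_3(1-L)+O(u^6r_3)\bigr),\\
h_4&\sim\bigl(L+O(u^6),\ L/r_4+O(u^6r_3),\ y(1+u^2)L+r_5+r_6+O(u^6r_3^2)\bigr).
\end{align*}
Both $u^6r_3^2$ and $u^4r_5$ have weight $12w-1\ge2w$. Dividing by the first entry, we get
\begin{equation}\label{eq:h4}
h_4\sim\bigl(1,\ 1/r_4+O(u^6r_3),\ y+r_5+r_6+u^2r_5(1+y^2)^2+O(u^2)\bigr).
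\end{equation}
This proves rows $3$ and $4$.

In the remaining rows, the terms of \eqref{eq:h4} and $r_5^{\pm1},r_6^{\pm1}$ have weight
at least $-3/23$. In rows $7$ and $8$, the monomials $r_7^{\pm1},r_8^{\pm1}$ have weight at
least $-2/23$. So any term that uses an explicit $e$ of \eqref{eq:F} in the last four steps
has final weight at least $1-13/23>0$. We may therefore put $e=0$ in those matrices, so that
$\RF_r$ becomes $(1,b,c)\mapsto(1,rb,c+1/r-r)$. This gives row $5$, and then the pairs
$(b,c)$
\begin{align*}
k=6:&\quad r_7+O(u^6r_3r_5^2),&& y+1/r_5+1/r_6+u^2r_5(1+y^2)^2+O(u^2);\\
k=7:&\quad 1/r_7+O(u^6r_3r_5^2),&& r_8+r_7/r_5+r_7/r_6+\eta(1+y^2)^2+O(u^2r_7);\\
k=8:&\quad y+O(u^6r_3r_5^2r_7),&& 1/r_8+r_7/r_5+r_7/r_6+\eta(1+y^2)^2+O(u^2r_7).
\end{align*}
The monomials $u^2r_5$, $u^6r_3r_5^2$, $r_7/r_5$, $u^2r_7$ and $u^6r_3r_5^2r_7$ have weights
$$
10w-1,\quad 25w-\tfrac52,\quad 5w-\tfrac12,\quad 15w-\tfrac32,\quad 38w-4 .
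$$
All are positive for $w\ge5/46$, and $v(\eta)>0$ at $w=3/26$.
\end{proof}

\subsection{Continuation of the generating series}

\begin{proposition}\label{prop:M}
Over $\Lambda$, the function $\mathcal Z$ is meromorphic near every weight with $\sigma=0$
and $w>5/46$, with a denominator all of whose binomials involve $u$. Hence $\M$ is
meromorphic for $v(X)>5/23$. For $5/46<w<3/26$ and small $\sigma>0$, the function
$\mathcal Z$ is the second entry of
\begin{equation}\label{eq:chain}
(r_1\cdots r_8)^{-2}R_1\cdots R_8\,\ZZ(h_8).
\end{equation}
\end{proposition}

\begin{proof}
Fix a small $\sigma>0$, and let $w$ decrease from $2$, where \eqref{eq:gen} converges, to
$5/46$. The weights of $r_1,\dots,r_8$ vanish at points $w_1>\dots>w_8$. By
Lemma~\ref{lem:table}, $h_k$ is dominant between $w_k$ and $w_{k+1}$, and $h_8$ remains
dominant down to $5/46$. At $w_k$, the monomial $r_k$ is the only one in row $k-1$ whose
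weight is not positive, so Lemma~\ref{lem:wall} applies. Thus $\mathcal Z$ continues along
the whole segment, and \eqref{eq:chain} holds at its end.

By compactness, there is one product $Q$ of binomials such that the Laurent series
$Q\mathcal Z$ converges on the segment. We may assume that no binomial contains a negative
power of $u$. The coefficient of $u^n$ is a Laurent polynomial in $y$, with exponents
between $-O(1)$ and $n+O(1)$. Multiplying a Laurent polynomial in $y$ by a binomial in $y$
shifts the least weight of its terms by a constant. So the binomials not involving $u$ may
be deleted from $Q$. The bound on the exponents now shows that $Q\mathcal Z$ converges for
$|v(y)|\le\sigma$ and $w\ge5/46+2\sigma$. Since $\sigma$ is arbitrarily small, the first
assertion follows. For $\M$, put $y=1$ and replace each $1-\nu$ by $1-\nu^2$.
\end{proof}

\begin{remark}
The reflection $R_1$ plays the part of the Poisson summation in \cite{Fl,Ju}. At $y=1$,
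the binomial $1-qr_3^2$ arising from row $2$ is $1-q^2X^3$. Its three zeros correspond to
Jung's term of period three.
\end{remark}

\subsection{Proof of the main theorem}

We need one more fact, also proved in Section~\ref{sec:cont}.

\begin{lemma}\label{lem:betti}
For each $q$ and $g$ there are $O(4^g)$ complex numbers $\gamma_l$ and signs, with an
absolute implied constant, such that the moment $M_1(g)$ over $\Ff_{q^m}$ equals
$\sum_l\pm\gamma_l^m$ for all $m\ge1$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\theta_0>\theta_1>\cdots$ be the weights $v(X)>5/23$ near which $\M$ is not
holomorphic over $\Lambda$. By Proposition~\ref{prop:M}, they are rational and can
accumulate only at $5/23$. Section~\ref{sec:sharp} shows that there are infinitely many.

Choose a denominator at each $\theta_i$, made of binomials $1-q^aX^b$ with $a/b=\theta_i$.
Let $\theta>5/23$ differ from all the $\theta_i$, and let $Q_\theta$ be the product of the
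denominators with $\theta_i>\theta$. Then $Q_\theta\M=\sum_gc_g(q)X^g$ converges at
$\theta$. So $v(c_g)\ge-\theta g-K$ for some $K=K(\theta)$.

Now fix $q$. By Lemma~\ref{lem:betti}, $c_g(q^m)=\sum n_l\gamma_l^m$, with distinct
$\gamma_l$ and nonzero integers $n_l$ satisfying $\sum|n_l|\ll_\theta4^g$. Moreover
$$
\max_l|\gamma_l|=\limsup_{m\to\infty}|c_g(q^m)|^{1/m}\le q^{\theta g+K}.
$$
Therefore, uniformly in $q$ and $g$,
\begin{equation}\label{eq:uniform}
c_g(q)\ll_\theta4^gq^{\theta g+K}.
\end{equation}

It follows that the complex function $\M$ is meromorphic in $|X|<\frac14q^{-5/23}$. Its
poles are roots of unity times the numbers $q^{-\theta_i}$. The orders of the poles and of
the roots of unity are bounded in terms of $i$. If the circle $|X|=q^{-\theta_i}$ lies in
this disc, let $P_{i,q}(g)q^{\theta_ig}$ be minus the sum of the residues of
$\M(X)X^{-g-1}$ on it. Otherwise put $P_{i,q}=0$. Cauchy's formula gives \eqref{eq:main}.
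\end{proof}

\section{Square-root cancellation}\label{sec:cont}

We now prove Proposition~\ref{prop:cont} and Lemma~\ref{lem:betti}. We first construct a
family of character sums with almost square-root cancellation and no main terms. We then
show that every series $Z_{il}(b,c)$ is built from these sums and one Euler product.

Let $I$ be a finite set of \emph{colours}, let $\n=(n_i)_{i\in I}$ be nonnegative integers,
and put $n=\sum n_i$. Let $U=U_\n$ be the variety of tuples of pairwise coprime monic
polynomials $f_i$ of degree $n_i$. Let $\jmath:U^\circ\to U$ be the locus where all $f_i$
are square-free. Let $\lambda(\n)$ be the largest size of a set of distinct nonempty words
in $I$ that together use each letter $i$ at most $n_i$ times.

\subsection{Cohomology modulo 2}

\begin{lemma}\label{lem:mod2}
Over $\mathbb C$, one has $H_c^{n+r}(U,R\jmath_*\Ff_2)=0$ for $r>\lambda(\n)$. If $|I|=2$,
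then $\sum_{n_1+n_2=n}\dim H_c^*(U^\circ_\n,\Ff_2)\ll2^n$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the integral sign local system on $U^\circ$. Filter $U$ by the number
$r$ of distinct real parts of the roots. Read the colours upwards on each vertical line,
with multiplicity. The components of the $r$-th stratum are then indexed by $r$-tuples of
nonempty words. Each meets $U^\circ$ in one cell of dimension $n+r$.

For $\jmath_!\mathcal S$, the resulting complex is the Fox--Neuwirth complex. It is the
part of multidegree $\n$ of the cobar complex of the free algebra
$\mathcal T=\Z\langle t_i:i\in I\rangle$, with the $t_i$ primitive. Equivalently, it is dual
to the bar complex of the shuffle algebra; see \cite[Corollary~4.5]{ETW} and its proof.

We claim that for $R\jmath_*\mathcal S$ one obtains instead the cobar complex of
$$
\mathcal D=\Z\langle t_i^k/k!:i\in I,\ k\ge1\rangle\subset\mathcal T\otimes\mathbb Q .
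$$
Let $\Delta_k$ be the set of effective divisors of degree $k$ on a vertical line. A
component of a stratum is homeomorphic to the product of $\mathbb R^r$ and one $\Delta_k$
for each maximal run of $k$ equal letters. Since different runs do not collide,
$R\jmath_*\mathcal S$ restricts to an external tensor product. So it suffices to prove the
following statement for one colour:

\smallskip
$(*)$ $H_c^*(\Delta_k,R\jmath_*\mathcal S)$ is $\Z$, placed in degree $k$, and the class of
the open cell is $k!$ times a generator.
\smallskip

\noindent Indeed, the spectral sequence then has a single row, consisting of free groups.
The map $\jmath_!\mathcal S\to R\jmath_*\mathcal S$ identifies that row with the stated
lattice in the cobar complex of $\mathcal T\otimes\mathbb Q$.

Statement $(*)$ is clear for $k=1$. Let $k\ge2$ and argue by induction. We have
$H^*(\mathbb C^k,\jmath_!\mathcal S)=0$, because scaling contracts $\mathbb C^k$ to the
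polynomial $T^k\notin U^\circ$. By duality, $H_c^*(\mathbb C^k,R\jmath_*\mathcal S)=0$. By
induction, the cohomology of the open set $r\ge2$ is computed by the part $r\ge2$ of the
cobar complex of the divided power algebra in degree $k$. The whole of that cobar complex
is acyclic, since it computes the degree $k$ part of $\operatorname{Ext}_{\Z[s]}(\Z,\Z)$.
So the open set has cohomology $\Z$ in degree $k+2$, generated by the coboundary of
$t^k/k!$. The long exact sequence for its complement $\mathbb R\times\Delta_k$ gives $(*)$.

Reducing modulo $2$, we obtain
$$
H_c^{n+r}(U,R\jmath_*\Ff_2)=\operatorname{Ext}^{r,\n}_{\mathcal A}(\Ff_2,\Ff_2),
$$
where $\mathcal A$ is the graded dual of $\mathcal D/2$. This is a connected commutative
Hopf algebra of finite type. By Borel's theorem \cite[Theorem~7.11]{MM}, it is a tensor
product of polynomial and truncated polynomial algebras in one variable. The transpose of
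the squaring map of $\mathcal A$ is an algebra endomorphism of $\mathcal D/2$ sending
$t_i^{2k}/(2k)!$ to $t_i^k/k!$. It is surjective, so squaring is injective and $\mathcal A$
is a polynomial algebra.

Hence $\operatorname{Ext}^r_{\mathcal A}$ is the $r$-th exterior power of the dual of the
space of indecomposables. In each multidegree, the dimension of that space is at most the
number of words. This proves the first assertion.

In the dual of $\mathcal T/2$, all squares of elements of positive degree vanish. So that
dual is an exterior algebra, on generators of degrees $d_l$, say. If $|I|=2$, then
$\prod(1+s^{d_l})=(1-2s)^{-1}$. The Hilbert series of its Ext algebra, by internal degree,
is
$$
\prod_l(1-s^{d_l})^{-1}=\prod_{k\ge0}(1-2s^{2^k})^{-1},
$$
whose coefficients are $O(2^n)$.
\end{proof}

We use the standard comparison between characteristic zero and odd characteristic. Let
$\mathcal K$ be a lisse $\mathbb Q_2$-sheaf on $U^\circ$ over $\Z[1/2]$. Then the dimensions
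of $H_c^a(U^\circ,\mathcal K)$ and $H^a_c(U,R\jmath_*\mathcal K)$ are the same over
$\overline\Ff_q$ as over $\mathbb C$. To see this, order the roots and take the
Fulton--MacPherson compactification, whose boundary has relative normal crossings. Both
groups are computed by the tame sheaf $\mathcal K$, extended by $*$ along some boundary
components and by $!$ along the others. These extensions have no vanishing cycles
\cite[XIII, \S2.1]{SGA}, and one concludes by taking invariants under the symmetric groups.
Over $\mathbb C$, rational Betti numbers are at most those of the reduction of a lattice
modulo $2$.

\begin{proof}[Proof of Lemma~\ref{lem:betti}]
Put $n=2g+1$, and let $V$ be the local system of the groups $H^1(\,\cdot\,,\Z_2)$ of the
curves $Y^2=D(T)$. Then
$L(\frac12,\chi_D)=\sum_k(-1)^kq^{-k/2}\operatorname{tr}(\mathrm{Frob}_D\mid\wedge^kV)$.
By the trace formula, it suffices to bound the sum of the Betti numbers of the $\wedge^kV$.
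As $n$ is odd, $V/2$ is a direct summand of the permutation module $\Ff_2^n$ on the roots.
Also $\wedge^k\Ff_2^n$ is the direct image of $\Ff_2$ from $U^\circ_{(k,n-k)}$. Now apply
Lemma~\ref{lem:mod2}.
\end{proof}

\subsection{Character sums without main terms}

Split $I=I_1\sqcup I_2$, and give each colour a sign. For a negative colour, let
$\omega_i$ be the M\"obius function $\mu$. For a positive colour, let
$\omega_i(f)=\prod_{P^2\mid f}(1-|P|)$. Put
$$
S(\n)=\sum_{(f_i)\in U(\Ff_q)}
\left(\frac{\prod_{i\in I_1}f_i}{\prod_{i\in I_2}f_i}\right)\prod_{i\in I}\omega_i(f_i).
$$

\begin{proposition}\label{prop:S}
One has $S(\n)\ll_\n q^{n/2+\lambda(\n)}$.
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the quadratic Kummer sheaf on $U^\circ$ attached to the resultant of
the two products, times the discriminants of the $f_i$ of negative colour. For $m\ge2$, the
rational cohomology of the space of square-free polynomials of degree $m$ is
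$\mathbb Q_2\oplus\mathbb Q_2(-1)[-1]$, and it vanishes with sign coefficients \cite{LS}.
The stalks of $R\jmath_*\mathcal K$ are tensor products of these groups over the multiple
roots, twisted by the Kummer sheaf of the resultant. Together with Pellet's formula for
$\mu$, this shows that the trace function of $R\jmath_*\mathcal K$ is the summand of
$S(\n)$, up to a constant sign.

By Lemma~\ref{lem:mod2} and comparison, the groups $H_c^a(U,R\jmath_*\mathcal K)$ have
dimensions independent of $q$, and they vanish for $a>n+\lambda(\n)$. It remains to show
that their Frobenius weights are at most $a+\lambda(\n)$. This needs an argument, because
$R\jmath_*$ raises weights.

The sheaf $R^1\jmath_*\mathbb Q_2(1)$ is the permutation sheaf on the multiple roots, and
the higher direct images are its exterior powers, twisted. So $H_c^a(U,R^k\jmath_*\mathcal K)$
is a sum, over decompositions $k=\sum k_i$, of groups
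$$
H_c^a(U',\mathcal K'\otimes\mathrm{sgn})(-k).
$$
Here $U'$ parametrizes points of $U$ with a factorization $f_i=G_iH_i^2$, where $H_i$ is
monic and square-free of degree $k_i$. For negative colours, $H_i=1$ and $G_i$ is
square-free. The sheaf $\mathrm{sgn}$ is the sign sheaf of the $H_i$, and $\mathcal K'$ is
a Kummer sheaf depending only on the $G_i$.

Consider a fibre of the projection to $(G_i)$, over a field with $q'$ elements containing
the roots of the $G_i$. It is the quotient of the complement of a hyperplane arrangement in
$\mathbb A^k$ by a product of symmetric groups. Hence Frobenius acts on
$H_c^{k+l}(\mathrm{sgn})$ of the fibre by the scalar $(q')^l$ \cite{Ki}. The generating
series of the traces is, up to signs, $\sum\prod_i\mu(H_i)s_i^{\deg H_i}$. It equals a power
series independent of $q'$, coming from the roots of the $G_i$, times
$$
\prod_P\Bigl(1-\sum_is_i^{\deg P}\Bigr)=\prod_{\text{Lyndon words }\pi}(1-q'\mathbf s^\pi).
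$$
So the trace is a polynomial in $q'$ of degree at most $\lambda(\n)$. It follows that
$H_c^{k+l}(\mathrm{sgn})=0$ for $l>\lambda(\n)$.

By Deligne's theorem \cite[3.3.1]{De} and the Leray spectral sequence, the Frobenius weights
of $H_c^a(U,R^k\jmath_*\mathcal K)$ are at most
$$
\max_{l\le\lambda(\n)}\bigl((a-k-l)+2l+2k\bigr)=a+k+\lambda(\n),
$$
as required.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:cont}}

We use countably many colours. To each we attach a monomial $\nu_i=e^k\z^\alpha$, with
$k\ge0$ and $0\ne\alpha\ge0$, allowing finitely many colours for each $\alpha$. Put
$$
\widetilde Z=\sum_\n q^{-n/2}S(\n)\prod_i\nu_i^{n_i}.
$$
Split $\widetilde Z$ into four parts according to the parities of $\sum_{I_1}n_i$ and
$\sum_{I_2}n_i$.

For each $K$, only finitely many words have $\z$-degree less than $K$. So a term of
$\z$-degree $m$ has $\lambda(\n)\le m/K+O_K(1)$. By Proposition~\ref{prop:S}, the four parts
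converge whenever all the variables have positive weight.

In $S(\n)$, each prime divides at most one $f_i$. Separate the primes of even and of odd
multiplicity. The four parts become
$Z_{il}(\widetilde B/\widetilde A,\widetilde C/\widetilde A)\prod_P\widetilde A_P$, where
$$
\widetilde A=1-\sum_{i\text{ positive}}\frac{(1-e)\nu_i^2}{1-e\nu_i^2},\qquad
\widetilde B=\sum_{i\in I_1}\phi_i,\qquad \widetilde C=\sum_{i\in I_2}\phi_i .
$$
Here $\phi_i=\nu_i(1-\nu_i^2)/(1-e\nu_i^2)$ for a positive colour, and $\phi_i=-\nu_i$ for
a negative one.

Adding a colour changes one of $\widetilde B-b\widetilde A$ and
$\widetilde C-c\widetilde A$ by $\pm\nu_i$, and otherwise affects only terms of higher
$\z$-degree. By induction on the degree, we can therefore choose the colours so that
$\widetilde B=b\widetilde A$ and $\widetilde C=c\widetilde A$ in $\Z[e][[\z]]$.

Finally, $\prod_P\widetilde A_P$ is a product of integer powers of binomials
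$1-qe^k\z^{2\alpha}$, with finitely many for each $\alpha$. When all the variables have
weight at least $\tau$, it is invertible apart from finitely many factors with $k=0$. These
factors give $Q$. \qed

\section{Optimality of the exponent}\label{sec:sharp}

At $w=5/46$ and $\sigma=0$, the last row of Lemma~\ref{lem:table} has one monomial of
weight zero in $B_8$ and four in $C_8$. They form the diagram $D_4^{(1)}$. We show that its
real roots produce poles that survive at the central point.

\subsection{Poles attached to roots}

Take independent variables $\mathbf t=(\xi,\eta_1,\dots,\eta_4)$ and $\z$. A \emph{star
triple} is
$$
h=(1,\ \xi+b',\ \eta_1+\dots+\eta_4+c'),
$$
where $b',c'\in\Z[[\z]]$ have no constant term. It is dominant on the orthant where all
variables have positive weight.

Identify the Laurent monomials in $\mathbf t$ with the root lattice of $D_4^{(1)}$, so that
$\alpha=\xi^n\prod\eta_i^{k_i}$ has
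\begin{equation}\label{eq:form}
(\alpha,\alpha)=2\sum_i(k_i-n/2)^2 .
\end{equation}
The radical is generated by $\delta=\xi^2\eta_1\eta_2\eta_3\eta_4$. By a \emph{root} we mean
a solution of $(\alpha,\alpha)=2$. A \emph{step} with parameter $\rho=\xi$ or $\rho=\eta_i$
applies $\RD_\xi$ or $\RF_{\eta_i}$, respectively. It also changes the coordinates
$\mathbf t$ by the simple reflection, which inverts $\rho$ and multiplies its neighbours by
$\rho$.

Let $H_\alpha$ be the hypersurface $\alpha=\kappa$. If $\alpha=\alpha_0^k$ with $\alpha_0$
primitive, we mean its component $\alpha_0=\kappa^{1/k}$. On $H_\alpha$, a binomial either
vanishes or is not a zero divisor. So the order of a pole along $H_\alpha$ is well defined.
By the identity principle, it is constant on connected sets of weights with $v(\alpha)=1/2$.

\begin{lemma}\label{lem:poles}
Let $h$ be a star triple, and let $\alpha$ be a monomial in $\mathbf t$ that is not a power
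of $\delta$.
\begin{enumerate}
\item On the orthant, $\ZZ(h)$ has at most a simple pole along $H_\alpha$, and none unless
$\alpha$ is a root.
\item Consider steps with parameters $\rho_1,\dots,\rho_m$ and matrices $S_1,\dots,S_m$.
Suppose that all $(\alpha,\rho_i)>0$ and that the final central coordinate is $\alpha$. Put
$(A',B',C')=S_m\cdots S_1h$ and $\ell=(A'+\kappa B')|_{H_\alpha}$. Then on $H_\alpha$,
$$
(1-\alpha/\kappa)\,\ZZ(h)
=\tfrac12E(\ell)\,(\rho_1\cdots\rho_m)^{-2}S_1\cdots S_m(1,\kappa^{-1},0).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We first check that $\ell-1$ is small. Just before step $i$, both $\rho_i$ and
$\alpha/\rho_i$ are positive roots or positive powers of $\delta$, and they pair
nonnegatively with $\alpha$. Undoing step $k$ makes only the positive root $1/\rho_k$
negative, and that root pairs negatively with $\alpha$. So $\rho_i$ and $\alpha/\rho_i$ are
positive in all earlier coordinates. Hence $0\le v(\rho_i)<1/2$ on $H_\alpha$, both in the
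orthant and on its open face $v(\rho_1)=0$. By \eqref{eq:F}, each $S_i$ then preserves the
smallness of $A-1$, $\kappa B$ and $\kappa C$.

We now induct on the sum of the exponents of $\alpha$. If an exponent is negative, there is
no pole, by Proposition~\ref{prop:cont}.

Suppose that $\alpha$ is a power of one coordinate $r$. Give the other variables large
weight. Then \eqref{eq:W}, or its analogue for $\RD_r$, converges by trivial estimates,
except for the zeta function in the term with trivial character. This proves (1) in this
case. For $\alpha=\xi$, the polar parts of $Z_{00}$ and $Z_{10}$ are both that of
$\frac12\prod_P(1+\kappa(\xi+b'))_P$, and $Z_{01}$ has none. The factor
$(1-\xi/\kappa)^{-1}$ of this product is exactly the one omitted from $E(\ell)$. This proves
(2) for $m=0$.

Otherwise, since $(\alpha,\alpha)>0$, some coordinate $\rho$ has $(\alpha,\rho)>0$. In (2)
we take $\rho=\rho_1$. The corresponding step $S$ lowers the sum of the exponents. Apply
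Lemma~\ref{lem:wall} at a weight with $v(\alpha)=1/2$ on the open face $v(\rho)=0$.

By \eqref{eq:F}, we have $Sh=A^*h^*$, where $h^*$ comes from a star triple in the new
coordinates by a substitution. Each extra variable is replaced by a monomial of positive
weight that is divisible by $e$ or by some $z_i$, and in which only $\rho$ can have a
negative exponent. If $\nu$ involves an extra variable, then after the substitution $q\nu^2$
either involves some $z_i$ or has positive weight. So $1-q\nu^2$ does not vanish on
$H_\alpha$, and the substitution cannot increase the order of the pole.

Extra variables enter $\ell$ with a factor $\kappa$. For the same reason, then, the
substitution creates no new monomial equal to $e$ in the factorization of $\ell$. By
\eqref{eq:flat}, $E(A^*)$ is invertible and is compatible with restriction to $H_\alpha$.
Both assertions now follow from the induction hypothesis and the identity principle.
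\end{proof}

\subsection{Evaluation of the residues}

Let $j=4N+1$ with $N$ odd and large, and put $\tau=1/(2j)$. We work at a weight with
$$
v(\xi)=0,\qquad v(\eta_i)=\tau,\qquad v(z_i)\ge4\tau .
$$
Call $v(\nu)/\tau$ the \emph{order} of $\nu$, and write $\mathrm O_k$ for a series whose
monomials have order at least $k$. Thus $e$ has order $2j$.

Put $\alpha_k=\delta^k\eta_1$ and $\alpha=\alpha_N$. Take steps at leaf $1$, at the centre,
and at the block of leaves $2,3,4$. Then repeat $N-1$ times a step at the centre followed by
the block of all four leaves. The central parameters are
$\xi\eta_1,\alpha_1,\dots,\alpha_{N-1}$, and the final central coordinate is $\alpha$.

The $k$-th block has parameters $\rho_{k,i}$, where $\rho_{1,i}=\xi\eta_1\eta_i$ for
$i\ge2$ and $\rho_{k+1,i}=\alpha_k/\rho_{k,i}$, with the convention $\rho_{1,1}=1/\xi$.
Their orders are
$$
(2k-2,2k,2k,2k)\ \text{ for odd }k,\qquad (2k+1,2k-1,2k-1,2k-1)\ \text{ for even }k .
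$$
All these orders are at most $2N$. Every parameter pairs with $\alpha$ to $1$ or $2$, so
Lemma~\ref{lem:poles}(2) applies. Its formula extends to our weight by
Lemma~\ref{lem:wall}.

We shall use the following consequence of \eqref{eq:F}. With
$\widehat A=1-er^2+e(1-r^2)\Delta$,
\begin{equation}\label{eq:Delta}
\RD_r\bigl(1,\,r(1+\Delta),\,c\bigr)=\frac{\widehat A}{1-e/r^2}
\Bigl(1,\ \frac1r\Bigl(1+\frac{(r^2-e)\Delta}{\widehat A}\Bigr),\
\frac{(r-e/r)c}{\widehat A}\Bigr).
\end{equation}

\begin{lemma}\label{lem:res}
\begin{enumerate}
\item $E(\ell)$ is an invertible function times $\prod_{i=2}^4(1-\eta_i/\eta_1)^{-1}$.
\item At $\xi=1$ and $\eta_i=q^{-\tau}$, the vector $S_1\cdots S_m(1,\kappa^{-1},0)$ is a
unit of $\Lambda$ times $(1,b^*,c^*)$, where $v(b^*-1)\ge1-O(\tau)$ and
$v(c^*)\ge-O(\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We must find $m_\nu(\ell)$ for the monomials $\nu\ne e$ of order exactly $2j$. Write
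the current triple as $A(1,b,c)$ and the current coordinates as $\xi',\eta_i'$. We regard
the first step as a block of one leaf. Between blocks and central steps, the orders of the
$\eta_i'$ differ by at most $2$. We show along the way that
\begin{equation}\label{eq:inv}
b=\xi'(1+\mathrm O_3),\qquad c=\sum\eta_i'+\eta'_{\min}\mathrm O_3,
\end{equation}
where $\eta'_{\min}$ is a leaf coordinate of least order. This holds at the start.

A central parameter $\rho$ has order between $1$ and $j-4$. By \eqref{eq:Delta}, the step
preserves \eqref{eq:inv} and multiplies $A$ by $(1+\mathrm O_{2j+2})/(1-e/\rho^2)$. This
contributes nothing of order $2j$.

A block $J$ of leaves, with parameters $\rho_i$, multiplies $A$ by the part even in $\kappa$
of $(1+\kappa c)\prod_J(1-\kappa\rho_i)/(1-\kappa/\rho_i)$. Since
$\kappa/\rho_i=\mathrm O_{2N+1}$, the block preserves \eqref{eq:inv}, and the terms
containing $\kappa^4$ are $\mathrm O_{2j+2}$. So the factor is
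$$
1+e\sum_{i\le k\text{ in }J}\frac1{\rho_i\rho_k}
+e\sum_{i\in J,\ k\notin J}\frac{\eta'_k}{\rho_i}+\mathrm O_{2j+1}.
$$
It is $1+\mathrm O_{j+1}$, so in order $2j$ its exponents $m_\nu$ are minus its
coefficients. Terms of order $2j$ occur only for $J=\{1\}$, and they are the
$e\eta_k/\eta_1$ with $k\ge2$.

Finally, $\ell=A(1+\kappa b)$, and $1+\kappa b=1+e+\mathrm O_{2j+3}$ on $H_\alpha$. This
proves (1).

(2) Here the matrices are applied in the reverse order. As $\RF_1$ is the identity, we may
include $\rho_{1,1}=1$ in the first block. We claim that just before block $k$ is applied,
the vector is a unit times $(1,\alpha_k^{-1}(1+\mathrm O_{2j}),\mathrm O_0)$. This holds for
$k=N$. Since $\prod_i\rho_{k,i}=\alpha_{k-1}\alpha_k$, the block turns the vector into a
unit times
$$
\bigl(1,\ \alpha_{k-1}(1+\mathrm O_{2j-4k-2}),\ \mathrm O_{-2k-1}\bigr).
$$
The order of $\alpha_{k-1}$ is $4k-3$. So for $k\ge2$, \eqref{eq:Delta} gives the claim for
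$k-1$. For $k=1$, the remaining matrices $\RD_{\eta_1}$ and $\RF_{\eta_1}$ give (2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:sharp}}

By Lemma~\ref{lem:table}, $h_8/A_8$ is obtained from a star triple $h$ by putting
$$
\xi=y,\qquad (\eta_1,\dots,\eta_4)=(\eta,\eta y^2,\eta y^2,\eta y^4),
$$
and replacing the $z_i$ by monomials of positive weight at $(w,\sigma)=(5/46,0)$. Let $p$
be the point $y=1$, $u=q^{-w}$, where $w=(5+1/j)/46$. We also write $p$ for its image in the
variables $\mathbf t,\z$. There $v(\eta)=\tau$, and $v(z_i)\ge4\tau$ for large $j$.

\emph{The poles through $p$.} By Lemma~\ref{lem:wall}(3), the function
$\ZZ^\circ=\ZZ(h)/(1-\xi^2)$ has a denominator made of binomials $1-q\nu^2$, where $\nu$ is
a monomial in $e,\mathbf t,\z$ with nonnegative exponents. Only those with $v(\nu)=1/2$
matter, and these do not contain $e$.

Suppose that such a $\nu$ specializes to $x^ay^be^k$, and put $l=46k-18a$. Then $l/46$ is
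its weight at $w=5/46$, and $46v(\nu)=l+a/j$. Thus $a=(23-l)j$, and so
$l\equiv5a\equiv-5jl\bmod23$. Since $j\not\equiv9\bmod23$ and $l$ is even, $46$ divides $l$.
For large $j$, each variable has at $p$ at least $3/4$ of its weight at $w=5/46$. So
$l\ge46$ would give $v(\nu)\ge3/4$. Hence $l=0$, and $\nu$ does not involve $\z$.

Therefore $\nu$ is a monomial in $\mathbf t$ of odd order $j$, and it is not a power of
$\delta$. By \eqref{eq:form}, the roots of order $j$ are the $\delta^N\eta_i$ and the
$\delta^N\xi\eta_i$. Put
$$
a_i=1-\delta^N\eta_i/\kappa,\qquad a_i'=1-\delta^N\xi\eta_i/\kappa,\qquad s=1-\xi .
$$
The $a_i$, $s$ and the $z_i-z_i(p)$ are local coordinates at $p$. By
Lemma~\ref{lem:poles}(1), $F=\ZZ^\circ\prod_ia_ia_i'$ is a power series over $\Lambda$ in
these coordinates.

\emph{The leading coefficient.} On $a_1=0$ we have $a_1'=s$ and $a_i=1-\eta_i/\eta_1$. So
Lemmas~\ref{lem:poles}(2) and \ref{lem:res} give
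$$
F|_{a_1=0}=(G+\text{terms of positive degree})\,a_2'a_3'a_4',
$$
where $G$ is a unit times $(1,b^*,c^*)$. By symmetry in the $\eta_i$, the corresponding
formula holds on each $a_i=0$, with the same $G$. Hence the terms of degree at most $3$ of
$$
F-G\,\Bigl(\prod a_i'-\prod a_i\Bigr)\Big/s
$$
are divisible by $a_1a_2a_3a_4$, so they vanish. On the line $y=1$, all the $a_i$ and $a_i'$
equal $a=1-\eta^j/\kappa$. We conclude that on this line
\begin{equation}\label{eq:five}
\ZZ^\circ=4G\,a^{-5}+O(a^{-4}).
\end{equation}

\emph{The factor $E(A_8)$.} Only finitely many monomials in the factorization of $A_8$ have
weight near $1$ when $w$ is near $5/46$. So for large $j$, those of weight $1$ at $p$ have
the form $ey^k$. By \eqref{eq:flat}, each reflection multiplies the first entry by
$$
\frac{(1+e\gamma/r)(1-er^2)}{(1+er\gamma)(1-e/r^2)} .
$$
By Lemma~\ref{lem:table}, a monomial $ey^k$ occurs here only twice. It occurs as $er_6/r_5$
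in the numerator for $R_5$, and as $er_6/r_5$ in the denominator for $R_6$. These two
contributions cancel, leaving that of $A_0=(1-ey^2)^{-1}$. Thus $(1-y^2)E(A_8)$ is
invertible at $p$.

\emph{Return to the first moment.} By \eqref{eq:chain} and \eqref{eq:five}, it remains to
show that the second entry of $R_1\cdots R_8(1,b^*,c^*)$ is a unit at $p$. Measure weights
in multiples of $1/46$, up to errors $O(1/j)$. Then $e$, $r_1=r_2$, $r_3=r_4$, $r_5=r_6$ and
$r_7=r_8$ have weights $46$, $-18$, $-8$, $-6$ and $-4$. By \eqref{eq:F} and
\eqref{eq:Delta}, the vector stays a unit times $(1,b,c)$, as follows.
$$
\begin{array}{c|c|c|c}
\text{after applying}&b&\text{weight of }\Delta&\text{leading term of }c\\\hline
R_8&r_7(1+\Delta)&\ge42&-r_7\\
R_7&(1+\Delta)/r_7&\ge34&-r_7^2\\
R_6,\ R_5&r_4(1+\Delta)&\ge32&-r_7^2\\
R_4&(1+\Delta)/r_4&\ge16&-r_4r_7^2\\
R_3&1+\Delta&\ge16&-r_4r_7^2
\end{array}
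$$
Next, $R_2$ gives $b=r_1(1+\Delta)$, where $\Delta$ has leading term $-er_2r_4r_7^2$, of
weight $12$. So $r_1^2\Delta$ is a unit of weight $-24$. By \eqref{eq:Delta}, the second
entry after $R_1$ is a unit.

We have shown that, over $\Lambda$, the function $\M$ has a pole of order $5$ at
$X_j=q^{-2w}$, whose leading coefficient is a unit. In particular,
$2w=\frac5{23}+\frac1{23j}$ is one of the $\theta_i$.

Take $\theta<2w$ in the proof of Theorem~\ref{thm:main}, and let $k$ be the order of
vanishing of $Q_\theta$ at $X_j$; it does not depend on $q$. The derivative of order $k-5$ of
$Q_\theta\M$ at $X_j$ is a unit of $\Lambda$. By the uniform bound \eqref{eq:uniform}, this
unit is represented, for large $q$, by the derivative of the complex function $Q_\theta\M$.
That derivative is therefore nonzero for all large $q$. So the complex function $\M$ has a
pole of order at least $5$ at $X_j$, and $P_{i,q}$ has degree at least $4$. \qed

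\begin{thebibliography}{99}
\bibitem{AK} J. C. Andrade and J. P. Keating, \emph{The mean value of $L(\frac12,\chi)$ in
the hyperelliptic ensemble}, J. Number Theory 132 (2012).
\bibitem{BDPW} J. Bergstr\"om, A. Diaconu, D. Petersen and C. Westerland,
\emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic
$L$-functions}, preprint, 2023.
\bibitem{CG} G. Chinta and P. E. Gunnells, \emph{Weyl group multiple Dirichlet series
constructed from quadratic characters}, Invent. Math. 167 (2007).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{SGA} P. Deligne and N. Katz, \emph{SGA 7 II}, Lecture Notes in Math. 340, Springer,
1973.
\bibitem{Di} A. Diaconu, \emph{On the third moment of $L(\frac12,\chi_d)$ I: the rational
function field case}, arXiv:1801.00486.
\bibitem{DPP} A. Diaconu, V. Pa\c sol and A. A. Popa, \emph{Quadratic Weyl group multiple
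Dirichlet series of type $D_4^{(1)}$}, arXiv:2111.11062.
\bibitem{DT} A. Diaconu and H. Twiss, \emph{Secondary terms in the asymptotics of moments of
$L$-functions}, J. Number Theory 252 (2023).
\bibitem{ETW} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox--Neuwirth--Fuks cells,
quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.
\bibitem{Fl} A. Florea, \emph{Improving the error term in the mean value of
$L(\frac12,\chi)$ in the hyperelliptic ensemble}, Int. Math. Res. Not. (2017).
\bibitem{Ju} H. Jung, \emph{The period-three secondary term in the mean value of
$L(\frac12,\chi_D)$ in the hyperelliptic ensemble}, arXiv:2608.22717.
\bibitem{Ju2} H. Jung, \emph{The first moment of quadratic Dirichlet $L$-functions in the
even hyperelliptic ensemble}, arXiv:2609.12764.
\bibitem{KS} M. Kapranov and V. Schechtman, \emph{Shuffle algebras and perverse sheaves},
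arXiv:1904.09325.
\bibitem{Ki} M. Kim, \emph{Weights in cohomology groups arising from hyperplane
arrangements}, Proc. Amer. Math. Soc. 120 (1994).
\bibitem{LS} G. I. Lehrer and L. Solomon, \emph{On the action of the symmetric group on the
cohomology of the complement of its reflecting hyperplanes}, J. Algebra 104 (1986).
\bibitem{Ma} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums
and Patterson's conjecture over $\mathbb F_q[t]$}, arXiv:2606.26440.
\bibitem{MM} J. W. Milnor and J. C. Moore, \emph{On the structure of Hopf algebras}, Ann. of
Math. 81 (1965).
\bibitem{Ro} M. Rosen, \emph{Number theory in function fields}, Springer, 2002.
\end{thebibliography}

\end{document}
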